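\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Rq}[thm]{Remark}
\newtheorem{Rqs}[thm]{Remarks}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\BE}{\mathrm{BE}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathbb L}
\newcommand{\Res}{\mathsf R}

\title[Ricci curvature bounded below in the mean]{Ricci curvature bounded below in the mean:\\ limit spaces and the Neumann problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
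We study Riemannian manifolds on which the inequality $\Ric\ge K$ holds only up to an error which is small in $L^1$. This is far below the exponent $n/2$ under which comparison geometry breaks down. We prove that the heat flow of such a closed $n$-manifold, seen from most of its points, is nevertheless close to the heat flow of an $\RCD(K,n)$ space. No assumption is made on the diameter, the volume or the topology, and the exponent $1$ is optimal. The main tool is a nonlinear heat equation with limited flux. As an application of the same estimates, we extend the Colbois--Maerten bound for the Neumann eigenvalues of a bounded domain to this setting.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines what remains of a lower Ricci curvature bound, for the heat equation and for the spectrum, when the bound holds only on average.

Our starting point is a theorem of B.~Colbois and D.~Maerten \cite{CM}, which extends to domains an inequality of P.~Buser \cite{Bu} for closed manifolds. We denote by $0=\lambda_1(\Omega)<\lambda_2(\Omega)\le\cdots$ the Neumann eigenvalues of $\Omega$.

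\begin{thm}[\cite{CM}]\label{cm}
Let $(M^n,g)$ be complete with $\Ric\ge-(n-1)a^2$. There are constants $A_n,B_n$ such that every smooth bounded domain $\Omega\subset M$ of volume $V$ satisfies
$$\lambda_k(\Omega)\le A_na^2+B_n(k/V)^{2/n},\qquad k\ge1 .$$
\end{thm}

For $K\in\mathbb R$, let $\rho_K$ be the smallest non-negative function with $\Ric\ge K-\rho_K$.

\begin{Rqs}
(1) Some geometric hypothesis is needed: in dimension $n\ge3$, the volume alone does not bound $\lambda_2$ \cite{CD}.

(2) Since the work of S.~Gallot \cite{Ga} and of P.~Petersen and G.~Wei \cite{PW}, much of comparison geometry is known to survive when $\rho_K$ is small in $L^p$ with $p>n/2$. Upper bounds for eigenvalues then hold \cite{PS}, and C.~Ketterer \cite{Ke} proved that the limit spaces satisfy the synthetic curvature condition $\RCD(K,n)$. A uniform Kato condition also yields eigenvalue bounds \cite{RW} and a theory of limit spaces \cite{CMT}.

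(3) For $p\le n/2$, the usual comparison theorems fail \cite{Au}.
\end{Rqs}

The proof of Theorem \ref{cm}, like Gromov's compactness theorem, rests on covering a ball by a controlled number of smaller balls. This property is lost if $\rho_K$ is only small in $L^1$. Indeed, for $n\ge3$, two arbitrary points can be joined by a handle of size $r$ at the cost $\int\rho_K=O(r^{n-2})$. Thus one can change the topology and destroy the distance at no cost.

However, such handles have small capacity, and heat hardly passes through them. This suggests the following

\medskip
\noindent\textbf{Question:} If $\rho_K$ is small in $L^1$, does the heat flow still behave as on a space with Ricci curvature at least $K$?
\medskip

All manifolds are connected and of dimension $n\ge2$. We write $|U|$ for the volume of $U$, $\Delta=\dv\nabla$, $P_t=e^{t\Delta}$, and $p_t$ for the heat kernel. We use the condition $\RCD(K,n)$ in the sense of \cite{EKS}, where it is written $\RCD^*(K,n)$, and we allow the space to be a point.

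\begin{defn}\label{reg}
Let $0<\e<1$. A point $x\in M$ is \emph{$(K,\e)$-regular} if there exist an $\RCD(K,n)$ space $(X,d,\mathfrak m)$, a ball $B=B(o,1/\e)\subset X$, a Borel set $U\subset M$ and a Borel map $\pi:U\to B$ sending the volume to $\mathfrak m|_B$, such that
\begin{gather}
\int_U\big|p_t(x,z)-p^X_t(o,\pi z)\big|\,dz<\e,\label{r1}\\
\frac1{|U|}\int_U\Big|\int_U\big(p_t(y,z)-p_t^X(\pi y,\pi z)\big)f(z)\,dz\Big|\,dy<\e\label{r2}
\end{gather}
for all $t\in[\e,1/\e]$ and all measurable $f$ with $|f|\le1$.
\end{defn}

The regular points form an open set. Our main result is a positive answer to the question.

\begin{thm}\label{t1}
For all $n\ge2$, $K\in\mathbb R$ and $\e\in(0,1)$, there exists $\delta=\delta(n,K,\e)>0$ with the following property. If $M^n$ is a closed Riemannian manifold with
$$\frac1{|M|}\int_M\rho_K\le\delta,$$
then the $(K,\e)$-regular points of $M$ have volume at least $(1-\e)|M|$.
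\end{thm}

\begin{Rqs}
(1) The manifold may be collapsed or arbitrarily large. Because of the handles above, no Gromov--Hausdorff statement is possible. The distance of $X$ is reconstructed from the heat flow. The proof gives no explicit value of $\delta$.

(2) The theorem is false with $\rho_K^p$ in place of $\rho_K$, for every $p<1$ (Remark \ref{opt}).

(3) Facts about the heat flow of $\RCD$ spaces now transfer to $M$. For example, if $K=n-1$ and $\e<1/4$, then $B=X$, and we get a form of the theorems of Myers and Lichnerowicz: at a regular point $x$,
$$\big\|p_t(x,\cdot)-1_U/|U|\big\|_{L^1(M)}\le C_ne^{-nt}+2\e,\qquad 1\le t\le1/\e .$$
\end{Rqs}

The estimates leading to Theorem \ref{t1} also give the corresponding extension of Theorem \ref{cm}.

\begin{thm}\label{t2}
Let $M^n$ be complete, with Ricci curvature bounded below by some constant. For every smooth bounded domain $\Omega\subset M$ of volume $V$, every $a\ge0$ and every $k\ge1$,
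$$\lambda_k(\Omega)\le C_n\Big(a^2+\Big(\frac kV\Big)^{2/n}+\frac1V\int_M\rho_{-(n-1)a^2}\Big),$$
where $C_n$ depends only on $n$.
\end{thm}

For closed surfaces and $\Omega=M$, this follows from A.~Hassannezhad's genus bound \cite{Has} and the Gauss--Bonnet formula.

The difficulty in both theorems is the term $\Ric(\nabla v,\nabla v)$ in Bochner's formula, since $\nabla v$ is large exactly where the curvature is concentrated. We replace the heat equation by a nonlinear equation with limited flux, for which this term is controlled in $L^1$, and we show that the two flows are close. This gives the classical estimates, with a small error, for one bounded solution. Random sampling extends them to families of solutions, and an induction on scales reaches the heat kernel. These families play the role of the separated sets of \cite{CM}.

Several ingredients are borrowed. Diffusions with limited flux appear in \cite{Bre}, and nonlinear Bochner formulas in \cite{KN}. The inequalities that we perturb are those of Li--Yau \cite{LY}, Hamilton \cite{Ham} and Bakry--\'Emery \cite{BGL}. The limit is identified with the help of \cite{AGS,EKS}. The related problem of removing small singular sets is studied in \cite{Ho,AS}.

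Section \ref{s2} treats a single solution and Section \ref{s3} treats families. Theorems \ref{t1} and \ref{t2} are proved in Sections \ref{s4} and \ref{s5}.

\section{A parabolic approach}\label{s2}

In Sections \ref{s2} and \ref{s3}, $M$ is complete. We fix numbers $V>0$ and $0<\delta\le\kappa$, and a bounded continuous function $r\ge0$, such that
\begin{equation}\tag{H}
\Ric\ge-(\kappa+r),\qquad \int_Mr\le\delta V .
\end{equation}
The letter $C$ denotes constants depending only on $n$. The boundedness of $r$ is used only for qualitative facts, such as $P_t1=1$. In this section $0<T\le1/(100\kappa)$, the symbol $\iint$ is the integral over $M\times(0,T)$, and $\square=\partial_t-\Delta$.

\begin{lem}\label{l1}
Let $f\in L^1(M)$, $0\le f\le1$, and $v=P_tf$. There exist smooth functions $u,\chi:M\times(0,T]\to[0,1]$ and a function $\mu\ge r$ such that $u=v$ and $\chi=1$ for small $t$, and:
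\begin{itemize}
\item[(a)] near the support of $\chi$, we have $\square u=0$ and $t|\nabla u|^2\le16$;
\item[(b)] $|\square\chi|+|\nabla\chi|^2+(1-\chi)(t^{-1}+tu_t^2)\le\mu$ everywhere, and $t^{-1}+t|\nabla^2u|^2\le\mu$ where $\nabla\chi\ne0$;
\item[(c)] $\displaystyle\iint\big(\mu+T^{-1}(u-v)^2+|\nabla v-\chi\nabla u|^2\big)\le CT\delta V$.
\end{itemize}
\end{lem}

\begin{proof}
Put $K_0=\kappa+\sup r$ and $\vartheta=\min\{1,(8K_0T)^{-1}\}$. Choose a smooth function $F$ on $[0,\infty)$ with
$$F(\xi)=\xi^2/2\ \text{ for }\xi\le4,\qquad\vartheta\le F''\le1,\qquad F'(\xi)\le5+\vartheta\xi .$$
We define $u$ by
$$u_t=\dv\sigma,\qquad\sigma=\frac{F'(\xi)}{\xi}\nabla u,\qquad\xi=\sqrt t\,|\nabla u|,\qquad u(0)=f .$$
The derivative $\mathcal A$ of $\sigma$ with respect to $\nabla u$ is symmetric, with eigenvalues in $[\vartheta,1]$. Hence there is a unique solution in $C([0,T];L^2)\cap L^2(0,T;H^1)$ \cite[Ch.~2]{Li}. It is smooth for $t>0$ \cite[Ch.~V]{LSU}, and $0\le u\le1$. Since $\Ric\ge-K_0$, we have $t|\nabla v|^2\le1$ for small $t$ \cite[\S4.7]{BGL}. By uniqueness, $u=v$ for small $t$.

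Every vector field satisfies
$$\dv(\nabla_\sigma\sigma)=\langle\sigma,\nabla\dv\sigma\rangle+q+\Ric(\sigma,\sigma),\qquad q=\operatorname{tr}(\nabla\sigma\circ\nabla\sigma).$$
Here $\nabla\sigma=\mathcal A\nabla^2u$, so that
$$q=|\mathcal A^{1/2}\nabla^2u\,\mathcal A^{1/2}|^2\ge\max\{u_t^2/n,\ \vartheta^2|\nabla^2u|^2\}.$$
Set $z=F(\xi)+u^2/2-100\kappa t$ and $J=t\nabla_\sigma\sigma+u\sigma$. We have
$$\partial_tF(\xi)=t\langle\sigma,\nabla u_t\rangle+\frac{\xi F'}{2t},\qquad\partial_t\frac{u^2}2=\dv(u\sigma)-\frac{\xi F'}t .$$
Therefore
\begin{equation}\label{z}
z_t=\dv J-D+100r,\qquad D=tq+t\Ric(\sigma,\sigma)+\frac{\xi F'}{2t}+100(\kappa+r).
\end{equation}
Now $t|\sigma|^2=F'^2\le100+2\vartheta\xi F'$. By (H) and the choice of $\vartheta$,
\begin{equation}\label{D}
D\ge tq+\frac{\xi F'}{4t}.
\end{equation}
If $M$ is not compact, we test the equation of $z+100\kappa t$ with the square of a Lipschitz cutoff, using $|J|\le(t|\nabla^2u|+u)|\nabla u|$ and $q\ge\vartheta^2|\nabla^2u|^2$. This shows that $\nabla^2u\in L^2$ and $J\in L^1$ away from $t=0$, which justifies the integrations by parts below.

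Let $\Psi$ be smooth and convex, with $\Psi=0$ on $(-\infty,1]$, $\Psi''>0$ on $(1,4)$ and $\Psi'=1$ on $[4,\infty)$. Where $z\le4$ we have $F(\xi)\le5$, hence $\xi<4$, $\sigma=\nabla u$ and $J=\nabla z$. Thus, on all of $M$,
$$\partial_t\Psi(z)=\dv(\Psi'J)-\Psi''|\nabla z|^2-\Psi'D+100\Psi'r .$$
As $\Psi(z)=0$ for small $t$, we obtain $\iint(\Psi''|\nabla z|^2+\Psi'D)\le100T\delta V$.

Let $\chi$ be a fixed smooth function of $z$, equal to $1$ for $z\le2$ and to $0$ for $z\ge3$, and let $\mu=C(\Psi''|\nabla z|^2+\Psi'D+r)$. Then (a) holds. Property (b) follows from \eqref{z} and \eqref{D}, because $\xi F'\ge1$ where $z\ge2$.

Finally, for $(\beta,y)=(\chi,u-v)$ and for $(\beta,y)=(1-\chi,v)$, we have
$$\square(\beta^2y^2)=y^2\square\beta^2-2\beta^2|\nabla y|^2-8\beta y\langle\nabla\beta,\nabla y\rangle\le-\beta^2|\nabla y|^2+C\mu .$$
Hence $\sup_t\int\beta^2y^2+\iint\beta^2|\nabla y|^2\le CT\delta V$. Together with $1-\chi\le T\mu$, this gives (c).
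\end{proof}

We now deduce the classical estimates for the linear flow $v$. Put $\phi(y)=y^2\log(2/y)$.

\begin{coro}\label{c1}
Let $f,v$ be as in Lemma \ref{l1}, let $0<\eta\le1$ and $\bar v=v+\eta$. If $0\le\omega\le1$ and $\int_M\omega\le V$, then
\begin{gather}
\iint\big(|\nabla v|^2-32/t\big)_+\le CT\delta V,\label{grad}\\
\iint\omega\,t^2\Big(\frac{|\nabla v|^2}{\bar v}-v_t-\frac n{2t}\bar v\Big)_+\le C\eta^{-2}T^2V\sqrt{T\kappa}.\label{ly}
\end{gather}
Assume moreover that $M$ is closed, $V=|M|$ and $\Ric\ge K-r$. Let $0\le\psi\in C_c^\infty(0,T)$ and $\varphi=P_{T-t}\varphi_0$ with $0\le\varphi_0\le1$. Then
\begin{gather}
\iint\varphi\big[(t\psi)'v^2-8\psi\,\phi(\bar v)\big]\le C'V\sqrt\delta,\label{ham}\\
\iint\varphi\Big[\frac4n\psi v_t^2-(\psi''-2K\psi')v^2\Big]\le C'V\sqrt\delta,\label{be}
\end{gather}
where $C'=C'(n,K,\kappa,T,\eta,\psi)$. In \eqref{be}, the assumption on $f$ is replaced by $|f|\le1$ and $|\Delta f|\le2$.
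\end{coro}

\begin{proof}
Inequality \eqref{grad} follows from (a) and (c). Put
$$w=u-v,\qquad E=\nabla v-\chi\nabla u,\qquad\bar u=u+\eta,\qquad I=|\nabla u|^2/\bar u .$$
Near the support of $\chi$, Bochner's formula for $\log\bar u$ gives
\begin{equation}\label{I}
\square I\le-\frac2n\frac{(I-u_t)^2}{\bar u}+2(\kappa+r)I .
\end{equation}
If $G$ is one of $tI$, $t|\nabla u|^2$, $\bar u\log(\bar u/2)$, then (a) and (b) give
\begin{equation}\label{cut}
\square(\chi G)\le\chi\square G+C\eta^{-2}\mu .
\end{equation}

\emph{Proof of \eqref{ly}.} We apply $2Y-2Y^2/(n\bar u)\le n\bar u/2$ to $Y=t(I-u_t)$, and note that $2(1-\chi)|u_t|\le\mu$. This gives
$$\square(\chi t^2I)\le\tfrac n2\bar v+2tv_t+\big[(\tfrac n2-2)w+2(tw)_t\big]+C\eta^{-2}T(\mu+\kappa).$$
Let $\mathcal Jy(t)=\int_0^tP_{t-s}y(s)\,ds$. Since $\chi t^2I$ is bounded and $P_t1=1$, Duhamel's principle yields
$$\chi t^2I\le\tfrac n2t\bar v+t^2v_t+R_1+R_2,$$
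where $R_1=\mathcal J[(\frac n2-2)w+2(tw)_t]$ and $R_2=C\eta^{-2}T\mathcal J(\mu+\kappa)$.

Multiplying $\square\mathcal Jy=y$ by $(\mathcal Jy)_t$ shows that $\|(\mathcal Jy)_t\|_2\le\|y\|_2$ on $M\times(0,T)$. Also $\mathcal J(tw)_t=(\mathcal J(tw))_t$. Hence $\|R_1\|_2\le CT\|w\|_2$. Moreover $\int\omega R_2\le C\eta^{-2}T^2\kappa V$ at each time, and
$$t^2|\nabla v|^2/\bar v-\chi t^2I\le C\eta^{-2}\big(T|w|+T^{3/2}|E|+T^2|E|^2\big).$$
We conclude by (c) and the Cauchy--Schwarz inequality, since $\iint\omega^2\le TV$.

\emph{Proof of \eqref{ham}.} For $G=\frac t2I+\bar u\log(\bar u/2)$, \eqref{I} gives $\square G\le trI$. Hence $\square(\chi G)\le C\eta^{-2}\mu$. As $\int G_+\to0$ when $t\to0$, we get $\int(\chi G)_+\le C'\delta V$. Since $t\chi|\nabla u|^2\le2\phi(\bar u)+4(\chi G)_+$, property (c) gives
$$\iint\big(t|\nabla v|^2-4\phi(\bar v)\big)_+\le C'V\sqrt\delta .$$
It remains to use the following identity, valid for $\alpha\in C_c^\infty(0,T)$ because $\square v^2=-2|\nabla v|^2$:
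\begin{equation}\label{ipp}
\iint\varphi\,\alpha'v^2=2\iint\varphi\,\alpha|\nabla v|^2 .
\end{equation}

\emph{Proof of \eqref{be}.} By \eqref{ipp}, we may replace $f$ by $(1+f)/2$. Then $0\le f\le1$ and $|v_t|\le1$. Bochner's formula, (b) and \eqref{cut} give
$$\square(\chi|\nabla u|^2)\le-2K\chi|\nabla u|^2-\tfrac2nu_t^2+C\mu/t .$$
We integrate against $\psi\varphi$. By (b) and (c), replacing $\chi|\nabla u|^2$ by $|\nabla v|^2$ costs at most $C'V\sqrt\delta$. Next, $u_t^2\ge v_t^2+2v_tw_t$, and
$$\Big|\iint\psi\varphi v_tw_t\Big|\le\|w\|_2\,\|(\psi\varphi v_t)_t\|_2\le C'V\sqrt\delta,$$
because the spectral theorem bounds $\varphi_t$ and $v_{tt}$ in $L^2$ by $C'\sqrt V$ on the support of $\psi$. We conclude by \eqref{ipp}.
\end{proof}

\section{Splitting the heat kernel}\label{s3}

The errors in Corollary \ref{c1} are proportional to $V$, so they say nothing about a single solution of small mass. We therefore treat many solutions at once.

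A \emph{packing} is a measurable family $\F=(f_\alpha)$ of integrable functions, indexed by a finite measure space, such that $0\le f_\alpha\le1$ and $\int f_\alpha\,d\alpha\le1$ on $M$. Given $\theta>0$, let $\Pi$ be a Poisson process of intensity $\theta\,d\alpha$. The \emph{sample} of $\F$ is $f=\min\{1,\sum_{\alpha\in\Pi}f_\alpha\}$.

\begin{lem}\label{l2}
For $k=1,2$, we have $\mathbb E(\sum_{\Pi}f_\alpha-1)_+^k\le\theta^2$ on $M$.

Let $(f^1_\alpha),\dots,(f_\alpha^m)$ be packings with the same index space, and $f^1,\dots,f^m$ their samples for the same $\Pi$. Let $Q_1,\dots,Q_m$ be Markov operators, and put $y_\alpha=(Q_jf_\alpha^j)_j$ and $y=(Q_jf^j)_j$. If $H\in C^2([0,\infty)^m)$ and $H(0)=0$, then, on $M$,
$$\Big|\mathbb EH(y)-\theta\int H(y_\alpha)\,d\alpha\Big|\le m^2\big(\|H'\|_\infty+\|H''\|_\infty\big)\theta^2 .$$
\end{lem}

\begin{proof}
Let $\Sigma=\sum_\Pi f_\alpha$. If $\Sigma\ge1$, then $(\Sigma-1)^k\le\Sigma^2-\Sigma\le\sum f_\alpha f_\beta$, the sum being over ordered pairs of distinct points of $\Pi$. This sum has expectation at most $\theta^2$, which proves the first claim.

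By that claim, replacing $y$ by $\sum_\Pi y_\alpha$ costs at most $m\|H'\|_\infty\theta^2$. Finally,
$$\Big|H\Big(\sum_\Pi y_\alpha\Big)-\sum_\Pi H(y_\alpha)\Big|\le\|H''\|_\infty\sum|y_\alpha||y_\beta|,$$
and we take expectations.
\end{proof}

Fix a bounded set $\Omega$ of volume $V$ and $0<\tau\le1/\kappa$, and put $\omega=(1-\tau\Delta)^{-1}1_\Omega$. Then
$$0\le\omega\le1,\qquad\int\omega=V,\qquad\tau\Delta\omega=\omega-1_\Omega,\qquad P_h\omega\le e^{h/\tau}\omega .$$
If $\Omega=M$, then $\omega=1$. We write $\langle y_\alpha\rangle=\frac1V\int_M\omega\int y_\alpha\,d\alpha$. For a packing, we have
\begin{equation}\label{mass}
\big|\partial_t\langle P_tf_\alpha\rangle\big|\le1/\tau .
\end{equation}
For $c>0$, define
$$D_c(y)=ye^{-cy},\qquad S_c(y)=y-D_c(y),\qquad\Phi_c(y)=\int_0^y(1-e^{-cs})\,ds .$$
Note that $S_c/2\le\Phi_c\le S_c\le\min\{y,cy^2\}$. The number
$$b(\F,t,c)=\langle S_c(P_tf_\alpha)\rangle\in[0,1]$$
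measures how much of the mass is still above the height $1/c$ at time $t$. It is almost increasing when $c$ grows like $t^{n/2}$.

\begin{lem}\label{l3}
Let $0<t_1<t_2\le1/(100\kappa)$, $c(t)=c_2(t/t_2)^{n/2}$ and $b(t)=b(\F,t,c(t))$. Then
$$b(t_2)-b(t_1)\ge\frac1{\tau V}\int_{t_1}^{t_2}\!\!\int_M(\omega-1_\Omega)\int\Phi_{c(t)}(P_tf_\alpha)\,d\alpha-\mathcal R\ge-\frac{t_2}\tau-\mathcal R,$$
where $\mathcal R=C(1+c_2)\big((t_2/t_1)^2+t_2/\tau\big)(t_2\kappa)^{1/12}$.
\end{lem}

\begin{proof}
For a single solution, a direct computation gives
$$\partial_t\big(S_{c(t)}(\bar v)\big)-\Delta\Phi_{c(t)}(\bar v)=c\bar ve^{-c\bar v}\Big(v_t+\frac n{2t}\bar v-\frac{|\nabla v|^2}{\bar v}\Big),$$
and $0\le c\bar ve^{-c\bar v}\le1$. We integrate against $\omega$ and apply \eqref{ly} with $T=t_2$ and $\eta=(t_2\kappa)^{1/6}$. Since $S_c$ and $\Phi_c$ are $2$-Lipschitz, we obtain the first inequality for one function $f$, with the error $C\big((t_2/t_1)^2+t_2/\tau\big)(t_2\kappa)^{1/6}$.

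We apply this to the sample of $\F$ with $\theta=(t_2\kappa)^{1/12}$, take expectations and divide by $\theta$. Lemma \ref{l2} concludes the proof, because $|S_c''|,|\Phi_c''|\le2c$.
\end{proof}

The error grows with $c$. To keep $c$ under control, we cut the functions into horizontal slices. Put
$$\eta(t)=(t/\tau)^{1/(12(n+7))},\qquad A(t)=\eta(t)^{-n-2}.$$

\begin{lem}\label{l4}
Let $t\le\tau/200$ and $A(t/4)\le c\le2A(t/4)$. Set $N=\lfloor2^nc/A(t)\rfloor$ and $c'=2^nc/N$, so that $N\le2^{n+2}$ and $A(t)\le c'\le2A(t)$. For every packing $\F$, there exists $s\in[0,\eta(t)t]$ such that the functions
$$f_{\alpha,l}=\min\{(NP_sf_\alpha-l)_+,1\},\qquad0\le l<N,$$
with the measure $d\alpha/N$, form a packing $\F'$ with
$$b(\F',t,c')\ge b(\F,t/4,c)-C\eta(t).$$
\end{lem}

\begin{proof}
Write $\eta=\eta(t)$ and $h=\eta^2t$. The function $Z(s)=\langle(P_sf_\alpha)^2\rangle$ takes values in $[0,1]$. So there is an integer $j\in[0,1/\eta]$ such that $s=jh$ satisfies $Z(s)-Z(s+h)\le\eta$. Put $w_\alpha=NP_sf_\alpha=\sum_lf_{\alpha,l}$. Clearly $\F'$ is a packing. Since $P_h\omega\le e^{h/\tau}\omega$,
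$$\langle P_h(w_\alpha^2)-(P_hw_\alpha)^2\rangle\le C\eta .$$

We first show that the slices with $l\ge1$ do not spread out. Let $c_1=\eta^{n+1}c'\ge1/\eta$. Fix a point of $M$ and let $a$ be the value of $P_hw_\alpha$ there. For $1\le l\le2a$, we use $D_{c_1}\le\eta$. The remaining slices with $l\ge1$ have sum at most $(w_\alpha-a-\frac12)_+\le\frac12(w_\alpha-a)^2$. Hence
$$\sum_{l\ge1}D_{c_1}(P_hf_{\alpha,l})\le2\eta P_hw_\alpha+\tfrac12\big(P_h(w_\alpha^2)-(P_hw_\alpha)^2\big),$$
and the mean $\langle\cdot\rangle$ of the left side is at most $C\eta$.

Apply Lemma \ref{l3} and \eqref{mass} to these slices on $[h,t]$, with $c_2=\eta c'$. Here $c(h)=c_1$ and $\mathcal R\le C\eta^{-n-1}\eta^{-4}\eta^{n+7}$. With $y_l=P_tf_{\alpha,l}$, we get $\langle\sum_{l\ge1}D_{\eta c'}(y_l)\rangle\le C\eta$. As $\min\{y,1/c'\}\le\eta y+eD_{\eta c'}(y)$, it follows that
$$\Big\langle\sum_{l\ge1}\min\{y_l,1/c'\}\Big\rangle\le C\eta .$$

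The function $D_{c'}$ is $1$-Lipschitz with values in $[0,1/c']$, so that
$$\sum_{l\ge0}D_{c'}(y_l)\le D_{c'}\Big(\sum_{l\ge0}y_l\Big)+2\sum_{l\ge1}\min\{y_l,1/c'\}.$$
Since $\sum_ly_l=NP_{s+t}f_\alpha$, this gives $b(\F',t,c')\ge b(\F,s+t,2^nc)-C\eta$. Finally, we apply Lemma \ref{l3} to $\F$ on $[t/4,s+t]$. The final value of the parameter is $2^nc(1+s/t)^{n/2}$. Replacing it by $2^nc$ costs at most $C\eta$, because $0\le c\,\partial_cS_c(y)\le y$.
\end{proof}

\begin{coro}\label{c2}
For each $\eta_0\in(0,1)$, there exist $\gamma,\vartheta_0>0$, depending only on $n$ and $\eta_0$, with the following property. If $T_0\le\vartheta_0\tau$, there exist numbers
$$0<t_0\le T_0/2,\qquad0<\nu\le\gamma T_0^{n/2},\qquad1\le c\le2\tau/T_0,$$
and a packing $\F=(f_{x,l})$ such that
$$\sum_lf_{x,l}=\nu\,p_{t_0}(x,\cdot),\qquad b(\F,T_0,c)\ge1-\eta_0 .$$
Here $l$ runs over a finite set with the counting measure, and $x$ runs over a compact set $L$ with the measure $dx/\nu$. If $M$ is closed, then $L=M$.
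\end{coro}

\begin{proof}
Choose $L$ whose interior carries at least $(1-\eta_0/4)V$ of the integral of $\omega$. Let $G(x)=(4\pi)^{-n/2}e^{-|x|^2/4}$, and choose $\gamma$ with $\int_{\mathbb R^n}Ge^{-\gamma G}\le\eta_0/4$.

We start at the time $t=4^{-j}T_0$, with $c=A(t)$ and $\nu=\gamma t^{n/2}/c$. There is a constant $C_L$ such that $p_s(x,\cdot)\le C_Ls^{-n/2}$ for $x\in L$ and $s\le1$. Put $t_0=(C_L\nu)^{2/n}$, which is $o(t)$ as $j\to\infty$. The functions $\nu p_{t_0}(x,\cdot)$ form a packing $\F$, and
$$b(\F,t,c)=\frac1V\int_M\omega(y)\int_Lp_{t+t_0}(x,y)\big(1-e^{-\gamma t^{n/2}p_{t+t_0}(x,y)}\big)\,dx\,dy .$$
By the small time asymptotics of the heat kernel and Fatou's lemma, this is at least $1-3\eta_0/4$ for large $j$.

We now apply Lemma \ref{l4} $j$ times. Each step replaces $\nu$ by $N\nu$ and $t_0$ by $t_0+s$, and preserves the relation $c\nu=\gamma t^{n/2}$. The losses form a geometric series of sum at most $C\eta(T_0)$, and the shifts $s$ add up to at most $2\eta(T_0)T_0$. It remains to take $\vartheta_0$ small.
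\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s4}

In this section $M$ is closed, $\Omega=M$, $V=|M|$, $r=\rho_K$, $\kappa=1+|K|$, $\tau=1/\kappa$, $T=1/(100\kappa)$ and $\delta\le1$.

We first show that any large set contains many \emph{clusters}, that is, subsets on which the heat kernel is comparable to the inverse of the volume for many pairs of points.

\begin{lem}\label{l5}
There exist $\Lambda\ge1$ and $T_0\le\min\{\e,T\}/4$, depending only on $n,K,\e$, with the following property. If $Z\subset M$ and $|Z|\ge\e V$, there exist $t\in[T_0/2,T_0]$, a set $W$ with $|W|\ge V/\Lambda$ and, for $x\in W$, a number $\lambda(x)>0$ and a set $E_x\subset Z$ such that:
\begin{itemize}
\item[(i)] $\lambda(x)1_{E_x}\le\Lambda p_t(x,\cdot)$;
\item[(ii)] the pairs $(y,z)\in E_x^2$ with $p_{2t}(y,z)\ge\lambda(x)/\Lambda$ have measure at least $\Lambda^{-3}\lambda(x)^{-2}$;
\item[(iii)] for $y\in E_x$, the integral of $p_{2t}(y,\cdot)$ over $\{p_{2t}(y,\cdot)>\Lambda^2\lambda(x)\}$ is at most $\e/4$.
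\end{itemize}
\end{lem}

\begin{proof}
Apply Corollary \ref{c2} with $\eta_0=\e^2/600$, and put $t=(T_0+t_0)/2$. Choose $x$ uniformly in $M$, then $y$ and $z$ independently with law $p_t(x,\cdot)$, and then $l$ with probability $P_{t-t_0}f_{z,l}(x)/(\nu p_t(z,x))$.

Let $Y=P_{T_0}f_{z,l}(y)$. The triple $(z,l,y)$ has density $Y/(\nu V)$. So Corollary \ref{c2} says that $\mathbb Ee^{-cY}\le\eta_0$, and $\mathbb P(Y<1/c)\le3\eta_0$. On the other hand, since $P_{t-t_0}f_{z,l}\le1$,
$$\mathbb P(Y\ge1/c\mid x,y,z)\le c\varrho,\qquad\varrho=\frac{p_{2t}(y,z)}{p_t(x,z)} .$$
Hence $\mathbb P(\varrho<\eta_0/c)\le4\eta_0$. Also $\mathbb E\varrho=1$, so $\mathbb P(\varrho>1/\eta_0)\le\eta_0$. The same holds with $y$ and $z$ exchanged. Thus $p_t(x,y)$, $p_t(x,z)$ and $p_{2t}(y,z)$ have bounded ratios, except with probability $10\eta_0$.

Let $\lambda(x)$ be a median of $p_t(x,z)$ given $x$. As $y$ and $z$ are conditionally independent, $p_t(x,y)$ is comparable to $\lambda(x)$ except with probability $20\eta_0$. The laws of $(x,y)$ and $(x,z)$ are symmetric. We thus get $\Lambda\ge16/\e^2$ and an event $\mathcal C$, of probability at least $1-70\eta_0\ge1-\e^2/8$, on which the six numbers
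$$\lambda(x),\ \lambda(y),\ \lambda(z),\ p_t(x,y),\ p_t(x,z),\ p_{2t}(y,z)$$
have ratios at most $\Lambda$.

Let $Z'$ be the set of $y\in Z$ with $\mathbb P(\mathcal C\mid y)\ge1-\e/4$. Then $|Z'|\ge\e V/2$, and $\mathbb P(y,z\in Z')\ge\e^2/4$ by the Cauchy--Schwarz inequality. So the event $\mathcal C\cap\{y,z\in Z'\}$ has probability at least $\e^2/8$. Let $W$ be the set of $x$ for which its conditional probability is at least $\e^2/16$. Then $|W|\ge\e^2V/16$, and the sets
$$E_x=\{y\in Z':\lambda(y)\le\Lambda\lambda(x),\ \lambda(x)\le\Lambda p_t(x,y)\}$$
satisfy (i)--(iii).
\end{proof}

We use two published results. Let $\E$ be a strongly local Dirichlet form on a measure space, with semigroup $P_t$. It satisfies $\BE(K,n)$ if \eqref{be} holds with right side $0$, for all $T>0$, $f\in L^2$ and $0\le\varphi_0\in L^2\cap L^\infty$.

\begin{itemize}
\item[(F1)] \cite[Cor.~2.3]{AGS}. Under $\BE(K,n)$, the form has a carr\'e du champ $\Gamma$, and $\Gamma(P_tf)$ is bounded for $f\in L^2\cap L^\infty$. Moreover $t(\partial_tP_tf)^2\le C_{n,K}P_t\Gamma(f)$ for $t\le1$ and $f$ in the domain of $\E$. We write $\LL=\{f:\Gamma(f)\le1\}$.
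\item[(F2)] \cite[Thms.~3.14, 3.17, 4.17]{AGS}, \cite[Thm.~7]{EKS}. Suppose that $\E$ satisfies $\BE(K,n)$ on a complete separable metric space $(X,d)$, with a measure of full support such that $\mathfrak m(B(o,R))\le c\,e^{cR^2}$ for some $c$. Suppose that every $f\in\LL$ has a continuous version and that $d(x,y)=\sup_{f\in\LL}|f(x)-f(y)|$. Suppose also that there is a continuous $\Theta\ge0$ with $\beta\circ\Theta\in\LL$ for all $1$-Lipschitz $\beta\in C^1_c(\mathbb R)$. Then $X$ is an $\RCD(K,n)$ space, and $P_t$ is its heat flow.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose that there are closed manifolds $M_i$ with $\delta_i\to0$, whose sets $Z_i$ of non-regular points satisfy $|Z_i|>\e V_i$. We apply Lemma \ref{l5} to $Z_i$, and we shall find a regular point in one of the clusters.

\medskip
\noindent\emph{Step 1: choice of a cluster.} Let $\Res=(1-\Delta)^{-1}$ and $h_x=\Res1_{E_x}$. By (i), $\int_W\lambda(x)h_x\,dx\le\Lambda$. For functions $f,f',\varphi_0$ with values in $[0,1]$, consider three \emph{defects}:
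\begin{itemize}
\item $\D_0=\iint(|\nabla P_tf|^2-256/t)_+$;
\item $\D_1$, the left side of \eqref{ham};
\item $\D_2$, the left side of \eqref{be} for $v=P_t\Res(f-f')$.
\end{itemize}
In $\D_1$ and $\D_2$ we allow every rational final time $T'\le T$, every rational $\eta$, and a countable dense set of $\psi$. We claim that, for any packings $(f_\alpha)$, $(f'_\alpha)$, $(\varphi_{0,\alpha})$, each defect satisfies
\begin{equation}\label{def}
\theta\int\D(f_\alpha,f'_\alpha,\varphi_{0,\alpha})\,d\alpha\le C'V(\sqrt\delta+\theta^2).
\end{equation}
For $\D_1$ and $\D_2$, this follows from Corollary \ref{c1} and Lemma \ref{l2}. Indeed, $v_t=v-P_t(f-f')$ in $\D_2$, so both integrands are smooth functions of images under Markov operators, and they vanish at $0$.

For $\D_0$, let $\tilde f=\sum_\Pi\pm f_\alpha$ with independent signs, and let $f$ be its truncation to $[-1,1]$. By Lemma \ref{l2}, $\mathbb E\iint|\nabla P_t(\tilde f-f)|^2\le\theta^2V$. Applying \eqref{grad} to $(1+f)/2$, we get $\mathbb E\D_0(\tilde f)\le CV(\delta+\theta^2)$. Jensen's inequality in the signs gives $\mathbb E\D_0(\tilde f)\ge\mathbb E\sum_\Pi\D_0(f_\alpha)$, which proves \eqref{def}.

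For an integer $j\ge1$, put
$$\mathfrak d(x)=\lambda(x)\sup\big\{\D(f,f',\varphi_0):0\le f,f',\varphi_0\le\min\{1,jh_x\}\big\}\ge0 .$$
Almost maximizers can be chosen measurably in $x$, by separability. They form packings for the measure $\lambda(x)dx/(j\Lambda)$ on $W$. So \eqref{def} with $\theta=\delta^{1/4}$ shows that the mean of $\mathfrak d$ over $W_i$ tends to $0$. By a diagonal argument, we choose $x_i\in W_i$ such that $\mathfrak d(x_i)\to0$ for every defect and every $j$.

From now on, $M_i$ carries the measure $\lambda(x_i)\,\mathrm{vol}$, and heat kernels are taken with respect to it. We write $E_i,h_i,t_i$ for the corresponding data. By (i), the measure of $E_i$ is at most $\Lambda$.

\medskip
\noindent\emph{Step 2: the limit Dirichlet form.} All limits are taken along a free ultrafilter. Let $m$ be the Loeb measure on the ultraproduct of the $M_i$ (see \cite{Lo,ES}). Every measurable set of finite measure is, up to a null set, an ultraproduct of Borel sets. A sequence $(f_i)$ bounded in $L^1\cap L^\infty$ defines a function $f=\lim f_i$ with $\|f\|_2=\lim\|f_i\|_2$, and such functions are dense in $L^2(m)$.

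The formula $P_tf=\lim P_tf_i$ defines a symmetric sub-Markov semigroup. By the spectral theorem, the maps $t\mapsto P_tf_i$ are equicontinuous in $L^2$ for $t>0$. So limits commute with integrals in time.

Let $h=\lim h_i$ and $Y=\{h>0\}$. The set $Y$ is $\sigma$-finite, and it is invariant because $P_th\le e^th$. On $L^2(Y)$, define $\E(f)=\lim_{t\to0}t^{-1}\int f(f-P_tf)$. The domain of $\E$ is stable under contractions and contains $h$. Its closure is therefore $L^2(Y,\mathcal B)$ for a $\sigma$-algebra $\mathcal B$. On this space $\E$ is a Dirichlet form, and $P_tf=P_t\,\mathbb E(f|\mathcal B)$ for all $f\in L^2(Y)$.

We check that $\E$ is strongly local. Consider the functions $\int\psi(t)P_tf\,dt$, with $\psi\in C_c^\infty(0,T)$ and $0\le f_i\le\min\{1,jh_i\}$. Their linear combinations $w=\lim w_i$ are dense in the domain of $\E$. For these, $\Delta w_i$ is bounded in $L^2$. By the control of $\D_0$, $|\nabla w_i|^2$ is the sum of a sequence bounded in $L^2$ and a sequence tending to $0$ in $L^1$.

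Let $\beta_1,\beta_2$ be smooth functions vanishing at $0$. Then $\Delta\beta_1(w_i)$ has the same decomposition, and $\|P_s\beta_2(w_i)-\beta_2(w_i)\|_2=O(\sqrt s)$ uniformly in $i$. Hence
\begin{align*}
\E(\beta_1(w),\beta_2(w))&=-\lim_{t\to0}\lim_i\frac1t\int_0^t\!\!\int\Delta\beta_1(w_i)\,P_s\beta_2(w_i)\,ds\\
&=\lim_i\int\beta_1'(w_i)\beta_2'(w_i)|\nabla w_i|^2 .
\end{align*}
This vanishes if $\beta_1'\beta_2'=0$. By continuity, the same is true for every $w$ in the domain, which is strong locality \cite[Ch.~I, \S3.3 and \S5.1]{BH}.

The control of $\D_2$ gives \eqref{be} with right side $0$ for a dense set of data, since $\Res$ has dense range in $L^2(Y,\mathcal B)$. The inequality is local in time, so it extends to all final times. Thus $\E$ satisfies $\BE(K,n)$. By (F1),
\begin{equation}\label{move}
\|P_tf-f\|_\infty\le C_{n,K}\sqrt t\qquad(f\in\LL,\ t\le1).
\end{equation}

In the control of $\D_1$, we let $\eta\to0$, use \eqref{ipp} in the limit space, and concentrate $\psi$ at the final time. This gives $t\,\Gamma(P_tf)\le4\phi(P_tf)$ for $t\le T$ and $f\in L^2(Y)$ with $0\le f\le1$. With $\ell(y)=\sqrt{\log(2/y)}$, this means that
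\begin{equation}\label{lip}
\sqrt t\,\big(R-\ell(P_tf)\big)_+\in\LL\quad\text{for all }R>0 .
\end{equation}

\medskip
\noindent\emph{Step 3: a set of finite diameter.} Let $t_*=\lim t_i$, and let $E$ be the ultraproduct of the $E_i$. Let $Q_i$ be the operator whose kernel is the indicator function of the set of pairs in (ii). These operators have bounded Hilbert--Schmidt norms. So their limit $Q$ has a non-negative symmetric kernel on $E\times E$, and $Q\le\Lambda P_{2t_*}$. By (ii), $Q\ne0$.

The kernel of $Q$ is thus bounded below on nine tenths of some rectangle $E'\times E''$ of positive measure. Let $A\subset E'$ be the set of points for which the corresponding section fills at least two thirds of $E''$. Then $m(A)>0$, and the kernel of $Q^2$ is bounded below on $A\times A$. So there is $c>0$ with
\begin{equation}\label{small}
P_{4t_*}f\ge c\,1_A\int_Af\qquad(f\ge0).
\end{equation}
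Since $h=\int_0^\infty e^{-s}P_s1_E\,ds$, this also shows that $A\subset Y$ up to a null set.

Let $f\in\LL$ and $a\in\mathbb Q$. Applying \eqref{move} to $|f-a|-|a|$, we get $P_{4t_*}|f-a|\le|f-a|+C_{n,K}$. By \eqref{small}, $c\int_A|f-a|\le|f(y)-a|+C_{n,K}$ for almost every $y\in A$. Taking $a$ close to $f(y)$, we see that the essential oscillation of $f$ on $A$ is at most a constant $D$ independent of $f$.

For an integer $k\ge1$, consider the functions $f\in\LL$ with $f\ge k1_A$. By \eqref{lip} and \eqref{small}, one of them is supported in a set of finite measure. Those below it form a closed convex subset of $L^2$, stable under minima. The element of least norm is therefore the smallest one. We call it $\zeta_k$. Then $\zeta_k\le k$, and $A_k=\{\zeta_k>0\}$ has finite measure.

If $f\in\LL$ and $a=\operatorname{ess\,inf}_Af$, then $\min\{\zeta_k,(f-a+k)_+\}$ is a competitor. So $f\ge a-k$ on $A_k$. Applying this to $\pm f$ gives
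\begin{equation}\label{osc}
\operatorname{osc}_{A_k}f\le D+2k\qquad(f\in\LL).
\end{equation}
For $j>k$ it also gives $\zeta_j\ge j-k$ on $A_k$. By \eqref{move}, $P_t1_{A_j}\ge1-(k+C_{n,K})/j$ on $A_k$ for $t\le1$. Hence $Y'=\bigcup_kA_k$ is invariant. We restrict $\E$ to $Y'$.

\medskip
\noindent\emph{Step 4: the space $X$.} We now recover the covering property. Let $0<a\le1/2$, and let $f\in\LL$ satisfy $0\le f\le1$ and $f\ge a$ on a non-null subset of $A_k$. By \eqref{move}, $P_tf\ge a/2$ on this subset for some $t=t(a)\le T$. By \eqref{lip} and \eqref{osc}, $P_tf$ is then bounded below on $A$. Therefore
\begin{equation}\label{low}
\int f\ge c(a,k)>0 .
\end{equation}

Take finitely many $f_1,\dots,f_J\in\LL$, and view $\mathbf f=(f_j)$ as a map to $\mathbb R^J$ with the maximum norm. If $w$ is in the essential range of $\mathbf f|_{A_k}$, then \eqref{low} applies to $\min\{\zeta_{k+1},(2a-|\mathbf f-w|)_+\}$. For $4a$-separated points $w$, these functions have disjoint supports in $A_{k+1}$. So $A_k$ splits into at most $m(A_{k+1})/c(a,k)$ pieces on which every $f_j$ oscillates by at most $8a$. This number does not depend on $J$. Together with \eqref{osc}, this shows that $\LL$ is totally bounded in $L^\infty(A_k)$ modulo constants.

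Choose a sequence $(f_j)$ in $\LL$ which contains the $\zeta_k$ and is dense for the seminorms $L^\infty(A_k)$. Put
$$d(y,z)=\sup_j|f_j(y)-f_j(z)| .$$
After removing a null set, each $A_k$ is totally bounded for $d$, and each bounded set lies in some $A_k$. Let $\pi$ be the map from $Y'$ to its separated completion, $\mathfrak m=\pi_*m$, and $X$ the support of $\mathfrak m$. The space $X$ is proper.

Every $f\in\LL$ is a $1$-Lipschitz function of $\pi$. By (F1), the multiples of such functions are dense in $L^2(Y',\mathcal B)$. So $\pi$ identifies this space with $L^2(X,\mathfrak m)$, and $d$ is the distance defined by $\LL$.

The function $\Theta=\sqrt{4t_*}\,\ell(P_{4t_*}1_A)$ is finite and $1$-Lipschitz, and by \eqref{lip} it has the property required in (F2). Thus $P_{4t_*}1_A$ has a Gaussian lower bound. As it is integrable, we get the volume growth required in (F2). We conclude that $X$ is an $\RCD(K,n)$ space and that, on $Y'$,
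\begin{equation}\label{inter}
P_tf(y)=\int_{Y'}p_t^X(\pi y,\pi z)f(z)\,dm(z)\qquad\text{for all }f\in L^2(m).
\end{equation}

\medskip
\noindent\emph{Step 5: back to $M_i$.} Take a countable dense set of functions $\beta\in C_c(X;[0,1])$, and write $\beta\circ\pi=\lim\beta_i$ with $0\le\beta_i\le1$ bounded in $L^1$. For almost every $y=(y_i)\in A$, we have
$$\lim P_{2t_i}\beta_i(y_i)=P^X_{2t_*}\beta(\pi y)\quad\text{for all these }\beta .$$
Fix such a point, with $y_i\in E_i\subset Z_i$, and put $o=\pi y$.

Let $q_i$ be equal to $p_{2t_i}(y_i,\cdot)$ where this function is at most $\Lambda^2$, and to $0$ elsewhere. By (iii), $\|q_i-p_{2t_i}(y_i,\cdot)\|_1\le\e/4$. Let $q=\lim q_i$, and let $\bar q$ be the density of $\pi_*(q\,m|_{Y'})$. Then
$$0\le P^X_{2t_*}\beta(o)-\int\beta\bar q\,d\mathfrak m\le\e/4$$
for all $\beta$. Hence $\|\bar q-p^X_{2t_*}(o,\cdot)\|_1\le\e/4$.

Divide $B=B(o,1/\e)$ into finitely many Borel sets $B_j$ of small diameter. Each $\pi^{-1}(B_j)$ is, up to a null set, an ultraproduct of sets $U_{j,i}\subset M_i$. We may take them disjoint. After shrinking them slightly, we may assume that their measures are $a_i\mathfrak m(B_j)$, with $a_i\to1$. As the volume has no atoms, there is a Borel map $\pi_i$ from $U_i=\bigcup_jU_{j,i}$ to $B$ which sends $U_{j,i}$ into $B_j$, and the measure to $a_i\mathfrak m|_B$.

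The heat kernel of $X$ is continuous. So replacing $\pi$ by $\pi_i$ causes an error which is as small as we wish, uniformly for $t\in[\e/2,1/\e]$, if the $B_j$ are small enough.

For any $s_i\in[\e,1/\e]$ and any $f_i$ with $|f_i|\le1_{U_i}$, identity \eqref{inter} shows that the left side of \eqref{r2}, at time $s_i$, has limit at most $\e/4$. Since $s_i-2t_i\ge\e/2$, we can also apply \eqref{inter} to $P_{s_i-2t_i}q_i$. It shows that the left side of \eqref{r1}, at $x=y_i$, has limit at most $3\e/4$.

The sequences $s_i$ and $f_i$ are arbitrary, and the factors $a_i$ and $\lambda(x_i)$ can be absorbed in $\mathfrak m$. So $y_i$ is $(K,\e)$-regular for some $i$. This contradicts $y_i\in Z_i$.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s5}

Let $r=\rho_{-(n-1)a^2}$, which we may assume integrable. Then (H) holds with
$$\delta=\kappa=(n-1)a^2+(k/V)^{2/n}+\frac1V\int_Mr .$$
We take $\tau=\vartheta_1/\kappa$, where $\vartheta_1>0$ is small and depends only on $n$. The constants $C$ below do not depend on $\vartheta_1$.

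Let $\F=(f_\alpha)$ be given by Corollary \ref{c2} with $\eta_0=1/2$ and $T_0=\vartheta_0\tau$. Our test functions are $v_\alpha=P_tf_\alpha$, for $T_0\le t\le T_1=T_0+8\tau$.

We first show that they are not small on $\Omega$. Put $c(t)=c\,(t/T_0)^{n/2}\le C$, $b(t)=b(\F,t,c(t))$ and $b_\Omega(t)=\frac1V\int_\Omega\int S_{c(t)}(v_\alpha)\,d\alpha$. For small $\vartheta_1$, Lemma \ref{l3} applies with $\mathcal R\le1/8$ and gives
$$b(t)\ge\frac38+\frac1\tau\int_{T_0}^t\Big(\frac b2-b_\Omega\Big).$$
If $\int_{T_0}^{T_1}b_\Omega\le\tau/8$, then $b\ge1/4$ on $[T_0,T_1]$, and hence $b(T_1)\ge5/4$, which is impossible. Since $S_c(y)\le cy^2$, we obtain
\begin{equation}\label{m}
\int_{T_0}^{T_1}\!\!\int_\Omega\int v_\alpha^2\,d\alpha\ge\tau V/C .
\end{equation}

Next, by \eqref{grad}, every $f\in L^1\cap L^\infty$ satisfies $\int_{T_0}^{T_1}\!\int_\Omega|\nabla P_tf|^2\le CV\|f\|_\infty^2$. We use the little Grothendieck theorem \cite[\S5]{Pi}: if $\mathcal U$ maps $\ell^\infty_N$ linearly to a Hilbert space, there is a probability vector $(w_j)$ with $\|\mathcal Uf\|^2\le\frac\pi2\|\mathcal U\|^2\sum w_jf_j^2$ for all $f$. We apply it to the conditional expectations of the $f_\alpha$ on finer and finer finite partitions of larger and larger compact sets. As $\int f_\alpha^2\,d\alpha\le1$, this gives
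\begin{equation}\label{en}
\int_{T_0}^{T_1}\!\!\int_\Omega\int|\nabla v_\alpha|^2\,d\alpha\le CV .
\end{equation}

Let $e_1,\dots,e_{k-1}$ be the first orthonormal Neumann eigenfunctions of $\Omega$. Then
$$\int_\Omega|\nabla v_\alpha|^2\ge\lambda_k(\Omega)\Big(\int_\Omega v_\alpha^2-\sum_{j<k}\Big(\int_\Omega v_\alpha e_j\Big)^2\Big).$$
Since $\int_Mv_\alpha\le\nu$ and $\int v_\alpha\,d\alpha\le1$, the Cauchy--Schwarz inequality gives $\int(\int_\Omega v_\alpha e_j)^2d\alpha\le\nu$. By \eqref{m} and \eqref{en},
$$CV\ge\lambda_k(\Omega)\,\tau\,(V/C-8k\nu).$$
Finally, $k\nu\le Ck\tau^{n/2}\le C\vartheta_1^{n/2}V$. For small $\vartheta_1$, we get $\lambda_k(\Omega)\le C/\tau=C\kappa/\vartheta_1$. \qed

\begin{Rq}\label{opt}
Neither theorem holds with the $L^p$ mean of the curvature when $p<1$.

Let $\Sigma$ be a closed orientable hyperbolic surface, with finite covers $\Sigma_j$ such that $|\Sigma_j|\to\infty$ and $\inf_j\lambda_2(\Sigma_j)>0$ \cite{Br}. A holomorphic $1$-form with simple zeros defines a flat metric on $\Sigma$, equal to $|z|^2|dz|^2$ near each zero. Replace it there by $(|z|^2+s^2\beta(z/s))|dz|^2$, where $\beta$ is a bump function. Then $\int\rho_0^p=O(s^{4-4p})$, which tends to $0$ with $s$.

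These metrics are conformal to the hyperbolic one, with uniformly bounded conformal factors. So the products $M_j$ of their lifts with a fixed flat torus have a uniform spectral gap, while $|M_j|\to\infty$. This rules out the $L^p$ version of Theorem \ref{t2}.

For Theorem \ref{t1}, rescale so that the gap is large, fix $s$ small and let $j\to\infty$. Suppose that $M_j$ has a $(0,\e)$-regular point, with $\e$ small. The Gaussian bounds on $X$ and \eqref{r1} bound $|U|$ independently of $j$. Then \eqref{r2} with $f=1$ gives $\int_UP_11_U\ge|U|/C$, which contradicts the size of the gap.
\end{Rq}

\end{document}
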